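\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Fb}{\overline F}
\newcommand{\Gm}{\mathbb G_{\rm m}}
\newcommand{\hg}{h_{\gcd}}
\newcommand{\Mah}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{The Bugeaud--Corvaja--Zannier bound holds uniformly\\ along curves in tori of dimension at least 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The (logarithmic) \emph{greatest common divisor} of elements $a_1,\dots,a_n$ of a number field $K$ is
$$\hg(a_1,\dots,a_n):=\sum_v d_v\log^+\frac1{\max_i|a_i|_v},\qquad d_v=\frac{[K_v:\Q_v]}{[K:\Q]},$$
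where $v$ runs over all places of $K$; see \cite{Sil}. It does not depend on $K$, and for rational integers it is $\log\gcd(a_1,\dots,a_n)$. It is at most the Weil height $h(a_i)$ of any nonzero $a_i$, and we take it to be $\infty$ if every $a_i$ vanishes. For $P=(x_1,\dots,x_n)\in\Gm^n(\Qb)$ and $N\geq1$, put
$$h(P):=h(x_1)+\dots+h(x_n),\qquad G(P,N):=\hg(x_1^N-1,\dots,x_n^N-1).$$
The trivial bound, valid when $P^N\ne1$, is $G(P,N)\le Nh(P)+\log2$.

Bugeaud, Corvaja, and Zannier \cite{BCZ} proved that $\log\gcd(a^N-1,b^N-1)=o(N)$ for multiplicatively independent positive integers $a$ and $b$. Corvaja and Zannier \cite{CZ} extended this to algebraic numbers: if two coordinates of $P$ are multiplicatively independent, then
\begin{equation}\label{eqCZ}
G(P,N)=o(N)\qquad\text{as }N\to\infty.
\end{equation}
These theorems, like their generalization by Levin \cite{Levin}, come from the Subspace Theorem for a fixed number field and a fixed finite set of places. They leave open whether (\ref{eqCZ}) is uniform as $P$ moves through the algebraic points of a curve, whose degrees are unbounded.

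We answer this question for every \emph{transverse} curve, that is, every irreducible curve over $\Qb$ lying in no translate of a proper subtorus.

\begin{theorem}\label{main}
Let $X\subset\Gm^n$ be a transverse curve, with $n\geq3$, and let $\epsilon>0$. There exists $N_0=N_0(X,\epsilon)$ such that
$$G(P,N)\le\epsilon Nh(P)$$
for all $N\geq N_0$ and all $P\in X(\Qb)$ having two multiplicatively independent coordinates.
\end{theorem}

The condition on $P$ excludes only finitely many points, by a theorem of Bombieri, Masser, and Zannier \cite[Theorem~2]{BMZ}.

The condition $n\ge3$ cannot be dropped. Let $\xi>1$ be a real root of $(T+1)^N-1=2(T^N-1)$, and let $P=(\xi,\xi+1)$. With $a=\xi^N$, we have $P^N=(a,2a-1)$, and so $G(P,N)\ge\frac12Nh(P)-O(1)$. The height of $P$ is bounded away from $0$ by \cite{Zhang}. Hence $h(a)\to\infty$, and \cite[Theorem~1]{BMZ} shows that $a$ and $2a-1$ are multiplicatively independent for large $N$.

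The main step towards Theorem~\ref{main} is a bound, independent of $N$, on the number of points with a large greatest common divisor.

\begin{theorem}\label{count3}
Let $X\subset\Gm^n$ be a transverse curve, with $n\ge3$. There are effective constants $c,\delta_0>0$, depending only on $X$, with the following property. If $N^{-1/8}\le\delta\le\delta_0$, then all but at most $c\,\delta^{-9}\log(1/\delta)$ points $P\in X(\Qb)$ satisfy
$$G(P,N)\le c\,\delta N(1+h(P)).$$
\end{theorem}

Two coordinates suffice when the third has small height.

\begin{theorem}\label{count2}
Let $X\subset\Gm^3$ be a transverse curve. There are effective constants $c,\delta_0>0$, depending only on $X$, with the following property. If $N^{-1/4}\le\delta\le\delta_0$, then all but at most $c\,\delta^{-4}\log(1/\delta)$ of the points $(x_1,x_2,x_3)\in X(\Qb)$ with $h(x_3)\le\delta^2$ satisfy
$$\hg(x_1^N-1,x_2^N-1)\le c\,\delta N.$$
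\end{theorem}

The exceptional sets are stable under Galois conjugation over a field of definition of $X$. We therefore obtain a saving at each individual point of large degree.

\begin{corollary}\label{degree}
Let $X\subset\Gm^n$ be a transverse curve, with $n\ge3$, and let $P\in X(\Qb)$ have degree $d$ over $\Q$. The following hold with effective implied constants depending only on $X$.
\begin{itemize}
\item[{\rm(a)}] If $P^N\neq1$, then $G(P,N)\ll N(1+h(P))\min(d,N)^{-1/10}$.
\item[{\rm(b)}] If $n=3$, $x_3$ is a root of unity, and $(x_1^N,x_2^N)\ne(1,1)$, then $\hg(x_1^N-1,x_2^N-1)\ll N\min(d,N)^{-1/5}$.
\end{itemize}
\end{corollary}

For example, given $\epsilon>0$, the bound $\hg((\zeta+1)^N-1,(\zeta-1)^N-1)\le\epsilon N$ holds as soon as both $N$ and the order of the root of unity $\zeta$ exceed a computable power of $2/\epsilon$. No relation between $N$ and the order is required.

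The closest earlier formulation of the uniformity problem that we know is an averaged one, due to Campagna and Dill \cite{CD}. They ask in their Problem~1 whether the ring $\Z[T]/(T^N-1,(T+1)^N-1,(T-1)^N-1)$ has $\exp(o(N^2))$ elements. Summing Theorem~\ref{count2} over roots of unity gives this with a power saving.

\begin{corollary}\label{ring}
Let $f,g\in\Z[T]$ be such that $f$, $g$, and $T$ are multiplicatively independent modulo constants. If $N\ge2$ and the ring $A_N=\Z[T]/(T^N-1,f^N-1,g^N-1)$ is finite, then
$$\log\#A_N\ll_{f,g}N^{7/4}(\log N)^{1/4}.$$
\end{corollary}

This remains far from the bound $O(N\log N)$ that the data in \cite{CD} suggest for their example, and we do not address their general conjecture. We also note that $N_0$ in Theorem~\ref{main} is ineffective, because we apply (\ref{eqCZ}) at finitely many points.

The proofs use Thue's method, in the form developed for powers of rational functions by Beukers \cite{Beu} and by Amoroso, Masser, and Zannier \cite{AMZ}. Write $u_i$ for the $N$th power of the $i$th coordinate function, and $u^j$ for a monomial in the $u_i$. Siegel's lemma gives an identity $\sum_j\psi_ju^j=0$ on the curve. At a point $P$, each $u^j(P)$ is congruent to $1$ modulo the greatest common divisor, which must therefore divide $\sum_j\psi_j(P)$. The same applies to the derivatives of the identity. With three functions $u_i$, both the degrees and the logarithmic heights of the $\psi_j$ can be made $O(\delta N)$.

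We thus succeed at $P$ provided that the twisted sum $\sum_j\psi_ju^j/u^j(P)$ vanishes to small order there. The argument of \cite{AMZ} controls this order at a cost of $O(N)$ in heights, which is affordable only when $h(P)$ is large. For the remaining points we argue differently. We show that only finitely many twists vanish identically, because a curve of such twists would produce a polynomial whose Mahler measure is too small for the effective Bogomolov bound. Among the other points, only boundedly many can be zeros of high order.

In Section~2, we show how an identity bounds the greatest common divisor. In Section~3, we construct the identity, study its twists, and prove Theorems~\ref{count3} and~\ref{count2}. In Section~4, we treat points of large height and deduce Theorem~\ref{main} and the two corollaries.

\section{Identities among powers and greatest common divisors}

Let $C$ be the smooth projective model of $X$, defined over a number field $k$ over which $X$ is also defined. Put $F=k(C)$ and $\Fb=\Qb(C)$. The first three coordinates give functions $f_1,f_2,f_3\in F^\times$ that are multiplicatively independent modulo constants. Set
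$$t:=f_3,\qquad \tau:=\deg t,\qquad r:=[F:\Q(t)]=[k:\Q]\,\tau,$$
and fix $\omega\ne0$ with $F=\Q(t,\omega)$. Implied constants depend only on these data unless we say otherwise.

Until \S\ref{secmain}, points $P$ lie in $C(\Qb)$ and are not zeros or poles of the $f_i$. We write
$$h_3(P):=\sum_{i=1}^3h(f_i(P)).$$
For fixed $\varphi\in\Fb$ we have $h(\varphi(P))\ll_\varphi1+h_3(P)$. If $\varphi$ is nonconstant, we also have $h_3(P)\ll_\varphi1+h(\varphi(P))$. Put $u_i=f_i^N$, and for $m\in\{2,3\}$ put
$$G_m(P):=\hg(u_1(P)-1,\dots,u_m(P)-1).$$
For the corresponding point of $X$ we have $G(P,N)\le G_3(P)\le G_2(P)$ and $h_3(P)\le h(P)$.

For a polynomial $p$, let $\|p\|$ be the sum of the absolute values of its coefficients. Let $\varepsilon_v=1$ if $v$ is archimedean, and $\varepsilon_v=0$ otherwise.

\begin{lemma}\label{coords}
Let $S\subset F$ be finite. There is a nonzero $q\in\Z[T]$ such that, for any product $\varphi$ of at most $L$ elements of $S$,
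$$q(t)^L\varphi=\sum_{b<r}p_b(t)\omega^b,\qquad p_b\in\Z[T],\quad\deg p_b\ll_SL,\quad\|p_b\|\le e^{O_S(L)}.$$
\end{lemma}

\begin{proof}
Choose $q$ so that, for each $\sigma\in S$, multiplication by $q(t)\sigma$ has a matrix over $\Z[t]$ in the basis $1,\omega,\dots,\omega^{r-1}$. Then multiply these matrices.
\end{proof}

The next lemma is a form of Eisenstein's theorem.

\begin{lemma}\label{eis}
There is a finite set $\Sigma\subset C(\Qb)$, containing the zeros and poles of $f_1,f_2,f_3,\omega$, and $dt$, with the following property. For each $P\notin\Sigma$ there are numbers $A_v\ge1$, indexed by the places of $k(P)$, with $\sum_vd_v\log A_v\ll1+h_3(P)$. If $\varphi$ is a product of at most $L$ elements of $\{f_1,f_2,f_3,\omega\}$, and $z=t-t(P)$, then the coefficient of $z^\ell$ in $\varphi/\varphi(P)$ has $v$-adic absolute value at most
$$\binom{L+\ell}{\ell}^{\varepsilon_v}A_v^\ell.$$
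\end{lemma}

\begin{proof}
First let $\varphi$ be one of the four functions, and write $\varphi=\varphi(P)(1+w)$ with $w=\sum_{\ell\ge1}w_\ell z^\ell$. Expand the minimal equation of $\varphi$ over $\Q(t)$ at $P$. For $P$ outside a finite set, the coefficient of $w$ is nonzero, and dividing by it gives
$$w=\sum_{(\alpha,\beta)}b_{\alpha\beta}(P)z^\alpha w^\beta.$$
Here the sum is finite, $2\alpha+\beta\ge2$ in each term, and the $b_{\alpha\beta}\in F$ are independent of $P$. By induction, $w_\ell$ is a polynomial of degree at most $2\ell-1$ in the $b_{\alpha\beta}(P)$, with nonnegative integer coefficients. The sum of these coefficients is at most $c_1^\ell$ for some constant $c_1\ge1$, by the implicit function theorem applied with all $b_{\alpha\beta}=1$.

Let $A_v=c_1^{\varepsilon_v}\max(1,|b_{\alpha\beta}(P)|_v)^2$, where the maximum runs over all $(\alpha,\beta)$ and all four functions. Then $|w_\ell|_v\le A_v^\ell$. Multiplying at most $L$ such series gives the lemma.
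\end{proof}

For an integer $s\ge1$, let $I=\{0,\dots,s\}^m$, and for $j\in I$ write $u^j=u_1^{j_1}\cdots u_m^{j_m}$.

\begin{proposition}\label{key}
For $j\in I$, let $\psi_j=\sum_{a<D,\,b<r}p_{jab}t^a\omega^b$, where the $p_{jab}$ are integers with $\sum|p_{jab}|\le e^B$. Let $\lambda=(\lambda_j)$ be a nonzero vector over $k$, with projective height $h(\lambda)$, and suppose that
$$\sum_j\lambda_j\psi_ju^j=0.$$
Let $P\notin\Sigma$, and suppose that the function $\Theta_P:=\sum_j\lambda_j\psi_ju^j/u^j(P)$ has order at most $M$ at $P$. Then, with $L=D+r+msN$,
$$G_m(P)\le h(\lambda)+B+Dh(t(P))+\log\binom{L+M}{M}+ms\log2+O\bigl((M+1)(1+h_3(P))\bigr).$$
\end{proposition}

\begin{proof}
Let $\ell=\ord_P\Theta_P$, and let $\theta_j$ be the coefficient of $z^\ell$ in $\lambda_j\psi_ju^j/u^j(P)$. Then $\theta:=\sum_j\theta_j$ is nonzero, whereas the identity gives $\sum_j\theta_ju^j(P)=0$. Thus
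\begin{equation}\label{eqtwo}
\theta=\sum_j\theta_j=\sum_j\theta_j\bigl(1-u^j(P)\bigr).
\end{equation}
Let $\rho_v=\max_{i\le m}|u_i(P)-1|_v$. If $\rho_v<1$, then $|1-u^j(P)|_v\le2^{ms\varepsilon_v}\rho_v$, and we use the second sum in (\ref{eqtwo}). Otherwise we use the first. Applying Lemma~\ref{eis} to each product $t^a\omega^bu^j$, we find in both cases that $|\theta|_v$ is at most
$$\min(1,\rho_v)\Bigl(2^{ms}e^B\binom{L+M}M\Bigr)^{\varepsilon_v}\max_j|\lambda_j|_v\,\max(1,|t(P)|_v)^D\max(1,|\omega(P)|_v)^rA_v^M.$$
The product formula for $\theta$ gives the result.
\end{proof}

Our identities will come from Siegel's lemma \cite[\S2.9]{BG}. It states that a system of $E$ homogeneous linear equations in $U>E$ unknowns, with integer coefficients bounded by $A\ge1$, has a nonzero integer solution bounded by $(UA)^{E/(U-E)}$.

\section{The number of points having a large greatest common divisor}

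We prove Theorem~\ref{count3} (the case $m=3$) and Theorem~\ref{count2} (the case $m=2$) together. Throughout, $\delta$ is smaller than a suitable constant $\delta_0$, and the parameters are as follows:
$$\begin{array}{llll}
m=3:&N\ge\delta^{-8},&s=\lceil\delta^{-2}\rceil,&D=\lceil\delta N\rceil;\\[2pt]
m=2:&N\ge\delta^{-4},&s=\lceil\delta^{-1}\rceil,&D=sN.
\end{array}$$
In both cases we put $M=\lceil\delta N/\log(1/\delta)\rceil$. With $L$ as in Proposition~\ref{key}, we then have
\begin{equation}\label{eqparams}
L\ll sN,\qquad 2\#I\le M\le N,\qquad s+\log(sN)+\log\binom{L+M}M\ll\delta N.
\end{equation}

For a nonzero Laurent polynomial $Q$, let $\Mah(Q)$ be its logarithmic Mahler measure, the mean of $\log|Q|$ over the unit torus. We use the following standard facts. We have $\Mah(Q)\le\log\|Q\|$. The measure is additive on products, is nonnegative for integer coefficients, and is unchanged by monomial substitutions of nonzero determinant. Finally, if $Q$ is a polynomial whose partial degrees sum to $\Delta$, then $\log\|Q\|\le\Mah(Q)+\Delta\log2$.

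\subsection{Constructing the identity}

\begin{proposition}\label{aux}
There is a nonzero $\Phi\in\Z[T,X_1,\dots,X_m]$, of degree less than $D$ in $T$ and at most $s$ in each $X_i$, such that
$$\Phi(t,u_1,\dots,u_m)=0\qquad\text{and}\qquad\log\|\Phi\|\ll\delta N.$$
When $m=3$, we may take $\Phi$ to be irreducible.
\end{proposition}

\begin{proof}
Each $t^au^j$ is a product of $O(sN)$ of the $f_i$. By Lemma~\ref{coords}, the identity amounts to $O(sN)$ linear equations with integer coefficients of size $e^{O(sN)}$. The number of unknowns is $U=D\cdot\#I$, and $U/(sN)\ge\delta^{-m}$ in both cases. Siegel's lemma gives a solution with
$$\log\|\Phi\|\ll\delta^m sN+\log U\ll\delta N.$$
When $m=3$, replace $\Phi$ by an irreducible factor that vanishes at $(t,u)$. This increases $\log\|\Phi\|$ by at most $(D+3s)\log2\ll\delta N$.
\end{proof}

Fix such a polynomial $\Phi=\sum_j\psi_j(T)X^j$. For $y\in\Gm^m(\Qb)$, we define the \emph{twist}
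$$\Phi_y:=\Phi(t,y_1u_1,\dots,y_mu_m)=\sum_jy^j\psi_j(t)u^j\in\Fb.$$
Let $Y$ be the set of $y$ for which $\Phi_y=0$. The next two subsections show that $Y$ is finite.

\subsection{A lower bound for Mahler measures}

For a nonzero Laurent polynomial $Q$ over a number field, put $\hat h(Q)=\sum_vd_v\Mah_v(Q)$. Here $\Mah_v$ is the logarithmic Mahler measure at an archimedean place, and the logarithm of the Gauss norm at a finite place. This height is nonnegative and additive on products. It is unchanged when $Q$ is multiplied by a nonzero constant or its variables are multiplied by roots of unity. If $Q$ has integer coefficients, then $\hat h(Q)\le\Mah(Q)$.

For an irreducible curve $Z\subset\Gm^2$, the height of an irreducible equation of $Z$ is the normalized height $\hat h(Z)$ of \cite{DP}. We need the following effective form of Bogomolov's conjecture.

\begin{theorem}[Amoroso--David, Zhang]\label{bog}
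There are effective absolute constants $c_0,\kappa>0$ such that every transverse curve $Z\subset\Gm^2$ satisfies $\hat h(Z)\ge c_0(\log(3\deg Z))^{-\kappa}$.
\end{theorem}

Indeed, the essential minimum of the height on $Z$ is at least $c_0(\deg Z)^{-1}(\log(3\deg Z))^{-\kappa}$ by \cite{AD}; see \cite{AV} for explicit constants. It is at most $\hat h(Z)/\deg Z$ by \cite{Zhang}.

\begin{lemma}\label{mahler}
Let $a_1,a_2\in\Z^3$ be linearly independent, with entries bounded by $E$ in absolute value. Let $\gamma_1,\gamma_2\in\Qb^\times$, and let $N_1,N_2$ be positive integers. If a nonzero $Q\in\Z[Z_1^{\pm1},Z_2^{\pm1}]$ satisfies $Q(\gamma_1f^{N_1a_1},\gamma_2f^{N_2a_2})=0$ in $\Fb$, then
$$\Mah(Q)\gg N_1N_2(\log3E)^{-\kappa}.$$
\end{lemma}

\begin{proof}
Let $C^\circ\subset C$ be the complement of the zeros and poles of the $f_i$. Choose $\beta_i$ with $\beta_i^{N_i}=\gamma_i$, and let $Z\subset\Gm^2$ be the closure of the image of $C^\circ$ under $(\beta_1f^{a_1},\beta_2f^{a_2})$. This is a transverse curve of degree $O(E)$. Its stabilizer $H\subset\Gm^2$ is therefore finite.

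We claim that $\#H\ll1$. The normalization $\widetilde Z$ has two units that are independent modulo constants. It thus has at least three punctures, and its Euler characteristic $\chi(\widetilde Z)$ is negative. Since $H$ acts freely on $\widetilde Z$, its order divides $\chi(\widetilde Z)$. The Riemann--Hurwitz formula for $C^\circ\to\widetilde Z$ gives $|\chi(\widetilde Z)|\le|\chi(C^\circ)|$, which proves the claim.

The polynomial $Q(Z_1^{N_1},Z_2^{N_2})$ has Mahler measure $\Mah(Q)$ and vanishes on every translate of $Z$ by $\mu_{N_1}\times\mu_{N_2}$. There are at least $N_1N_2/\#H$ distinct translates, each of height $\hat h(Z)$. Hence $\Mah(Q)\ge N_1N_2\hat h(Z)/\#H$, and we apply Theorem~\ref{bog}.
\end{proof}

\subsection{Only finitely many twists vanish identically}

When $m=3$, we first eliminate $T$ between the identity and its derivative.

\begin{lemma}\label{elim}
Let $m=3$. There is a nonzero $R\in\Z[X_1,X_2,X_3]$ with $\Mah(R)\ll\delta^2N^2$ such that $R(y_1u_1,y_2u_2,y_3u_3)=0$ for all $y\in Y$.
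\end{lemma}

\begin{proof}
If $\Phi$ does not involve $T$, take $R=\Phi$. Assume from now on that it does.

Write $'$ for $d/dt$, and extend this to a derivation $\DD$ of $\Fb[X]$ by setting $\DD X_i=N(f_i'/f_i)X_i$. Let $\phi=\Phi(t,X)\in F[X]$. The value of $\DD\phi$ at $X=yu$ is $(\Phi_y)'$, so $\DD\phi$ vanishes there for all $y\in Y$.

We claim that $\phi$ and $\DD\phi$ are coprime in $\Fb[X]$. Suppose that $W=\sum_jW_jX^j$ is an irreducible common factor. As $\phi$ is irreducible over $\Q(t)$, it is squarefree over $\Fb$. Hence $W$ divides $\DD W$, and comparing degrees gives $\DD W=aW$ with $a\in\Fb$. In terms of coefficients, this says that
$$(W_ju^j)'=aW_ju^j\qquad\text{for all }j.$$
The polynomial $W$ is not a monomial, since otherwise $\Phi=\pm X_i$ for some $i$. So it has two nonzero coefficients $W_j$ and $W_l$. Their ratio is a constant multiple of $u^{l-j}$, and thus has degree at least $N$ as a function on $C$.

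Now consider the geometric height $-\sum_{x\in C(\Qb)}\min_j\ord_xW_j$ of $W$. It is at least $\deg(W_j/W_l)\ge N$. By Gauss's lemma, it is at most the geometric height of $\phi$, which is at most $\tau D<N$. This contradiction proves the claim.

Choose a fixed nonzero $q\in\Z[T]$ such that multiplication by each $q(t)f_i'/f_i$ has a matrix over $\Z[t]$ in the basis $1,\dots,\omega^{r-1}$. Let $\Psi(t,X)$ be the norm of $q(t)\DD\phi$ from $F[X]$ to $\Q(t)[X]$. It is an $r\times r$ determinant whose entries are fixed $\Z[T]$-linear combinations of $\partial_T\Phi$ and the $NX_i\partial_{X_i}\Phi$. Therefore
$$\Psi\in\Z[T,X],\qquad\deg_T\Psi\ll\delta N,\qquad\log\|\Psi\|\ll\delta N.$$
Since $\phi$ is defined over $\Q(t)$, the claim shows that it is coprime to every conjugate of $\DD\phi$. Thus $\Phi$ does not divide $\Psi$, and the resultant $R=\operatorname{Res}_T(\Phi,\Psi)$ is nonzero. Sylvester's determinant gives
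$$\log\|R\|\le\deg_T\Psi\cdot\log\|\Phi\|+\deg_T\Phi\cdot\log\|\Psi\|\ll\delta^2N^2.$$
Finally, $R$ lies in the ideal $(\Phi,\Psi)$, and $\DD\phi$ divides $\Psi(t,X)$. So $R(yu)=0$ for all $y\in Y$.
\end{proof}

\begin{proposition}\label{finite}
The set $Y$ is finite, and $\#Y\le(ms)^m$.
\end{proposition}

\begin{proof}
Express the functions $\psi_j(t)u^j$ in a basis of their span over $\Qb$. This shows that $Y$ is cut out in $\Gm^m$ by polynomials of degree at most $ms$. By B\'ezout's inequality, the degrees of its irreducible components sum to at most $(ms)^m$. It therefore suffices to show that $Y$ contains no irreducible curve $Y_0$ of degree at most $(ms)^m$.

Suppose that it does. Choose a place of $Y_0$ at which some coordinate has a zero or a pole. In terms of a local parameter $\pi$, we have
$$y_i=\pi^{\nu_i}(\gamma_i+O(\pi)),\qquad\gamma_i\in\Qb^\times,\quad0\ne\nu\in\Z^m,\quad|\nu_i|\le(ms)^m.$$
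Let $R$ be as in Lemma~\ref{elim} if $m=3$, and let $R=\Phi$ if $m=2$. In either case, $R$ is an integer polynomial in three variables that vanishes under the substitution $T=t$, $X=yu$, for every $y\in Y_0$.

Let $R_\nu$ be the sum of those terms of $R$ whose exponent $j$ in $X$ minimizes $j\cdot\nu$. Taking the coefficient of the lowest power of $\pi$, we see that $R_\nu$ vanishes under the substitution $T=t$, $X=\gamma u$. After a unimodular monomial change of variables, $R_\nu$ becomes the lowest term of $R$ with respect to one variable. Jensen's formula in that variable gives $\Mah(R_\nu)\le\Mah(R)$.

Suppose that $m=3$. The lattice $\nu^\perp\cap\Z^3$ has covolume at most $|\nu|$, so it has a basis $a_1,a_2$ with entries $O(s^3)$. Up to a monomial, $R_\nu$ equals $Q(X^{a_1},X^{a_2})$ for an integer Laurent polynomial $Q$. Lemma~\ref{mahler}, with $N_1=N_2=N$, yields
$$N^2(\log s)^{-\kappa}\ll\Mah(Q)\le\Mah(R)\ll\delta^2N^2.$$

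Suppose that $m=2$, and let $b$ generate $\nu^\perp\cap\Z^2$. Up to a monomial, $R_\nu$ equals $Q(T,X^b)$. We apply Lemma~\ref{mahler} with $a_1=(0,0,1)$, $N_1=1$, $a_2=(b,0)$, and $N_2=N$. This yields
$$N(\log s)^{-\kappa}\ll\Mah(Q)\le\Mah(\Phi)\ll\delta N.$$

Since $\log s\ll\log(1/\delta)$, both conclusions are false once $\delta_0$ is small enough.
\end{proof}

\subsection{Counting the exceptional points}

We apply Proposition~\ref{key} to the identity $\Phi(t,u)=0$, with all $\lambda_j=1$. The function $\Theta_P$ is then the twist $\Phi_y$ with $y=u(P)^{-1}$. Besides $\Sigma$, we discard two sets of points.

\medskip\noindent\emph{Points with $\Theta_P=0$.}
For these, $u(P)^{-1}\in Y$. If $u(P)=u(P_0)$, then
$$\bigl(f_1(P)/f_1(P_0),\,f_2(P)/f_2(P_0)\bigr)$$
is a torsion point on a translate of a fixed transverse plane curve. By a theorem of Beukers and Smyth \cite{BS}, the number of torsion points on a transverse plane curve is effectively bounded in terms of its degree alone. So each $y\in Y$ accounts for $O(1)$ points $P$. By Proposition~\ref{finite}, we discard $O(s^m)$ points.

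\medskip\noindent\emph{Points with $\Theta_P\ne0$ and $\ord_P\Theta_P>M$.}
All the functions $\Theta_P$ lie in the span of the $\psi_j(t)u^j$, which has some dimension $\rho\le\#I$. The poles of this span are bounded by a divisor supported in $\Sigma$, of degree $\Delta\ll sN$. By Pl\"ucker's formula, the ramification weights of the resulting linear series sum to
$$\rho\Delta+\rho(\rho-1)(g_C-1)\ll s^{m+1}N,$$
where $g_C$ is the genus of $C$. A point $P\notin\Sigma$ of the kind considered has weight at least $M-\rho\ge M/2$. So we discard $O(s^{m+1}N/M)$ points.

\medskip
In total we have discarded $O(s^{m+1}\delta^{-1}\log(1/\delta))$ points. This is $O(\delta^{-9}\log(1/\delta))$ when $m=3$, and $O(\delta^{-4}\log(1/\delta))$ when $m=2$. At every other point, Propositions~\ref{key} and~\ref{aux} together with (\ref{eqparams}) give
$$G_m(P)\ll\delta N(1+h_3(P))+Dh(t(P)).$$
When $m=3$ we have $D\ll\delta N$, and Theorem~\ref{count3} follows. When $m=2$ and $h(t(P))\le\delta^2$, we have $h_3(P)\ll1$ and $Dh(t(P))\ll\delta N$, and Theorem~\ref{count2} follows. Every constant that we have used is effective. \qed

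\section{The uniform bound along a curve}

\subsection{Points of large height}

The exceptional points of Theorem~\ref{count3} have bounded degree, but they may depend on $N$. We now bound their heights. The argument adapts the construction and the Wronskian estimate of \cite{AMZ}.

\begin{proposition}\label{large}
For every $\epsilon>0$ there are $h_0$ and $N_1$ such that $G_2(P)\le\epsilon Nh_3(P)$ whenever $N\ge N_1$ and $h_3(P)\ge h_0$.
\end{proposition}

\begin{proof}
Take $m=2$ and fix a large $s$. For $J\subset I$ with $\#J\ge2$, put
$$E_J:=-\sum_{x\in C(\Qb)}\min_{j\in J}\ord_x(f^j)\,[x],\qquad\Delta_J:=\deg E_J.$$
Choose $J$ to minimize $\Delta_J/(\#J-1)$, and call the minimum $\mu$. Comparison with the set $I$ shows that $\mu\ll1/s$. Put $\eta=1/(s\cdot\#I)$ and $D=\lceil(\mu+\eta)N/\tau\rceil$.

We look for an identity $\sum_{j\in J}\psi_ju^j=0$ with $\psi_j=\sum_{a<D,\,b<r}p_{jab}t^a\omega^b$ and $p_{jab}\in\Z$. There are $[k:\Q]\tau D\cdot\#J$ unknowns. The poles of each $\psi_j$ are bounded by $E_0=D(t)_\infty+r(\omega)_\infty$. So the sum lies in the Riemann--Roch space of $E_0+NE_J$, whose dimension over $\Q$ is at most $[k:\Q](\tau D+N\Delta_J+O(1))$. The number of unknowns thus exceeds the rank of the system by at least $\eta N-O(1)$. For large $N$, Lemma~\ref{coords} and Siegel's lemma give a nonzero solution with $\log\sum|p_{jab}|\ll_sN$.

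Among the indices with $\psi_j\ne0$, choose a minimal set $J'$ for which the functions $\psi_ju^j$ are linearly dependent over $k$. Put $\rho=\#J'-1\ge1$. The relation
$$\sum_{j\in J'}\lambda_j\psi_ju^j=0$$
is unique up to scaling, also over $\Qb$, and all its coefficients are nonzero. In a basis of $k$ over $\Q$, it is a linear system in $O_s(1)$ unknowns, with integer coefficients of size $e^{O_s(N)}$ by Lemma~\ref{coords}. Cramer's rule gives $h(\lambda)\ll_sN$. We apply Proposition~\ref{key} to this relation.

If $\Theta_P=0$, then uniqueness forces the values $u^j(P)$, for $j\in J'$, to coincide. In that case $f^{j-l}(P)$ is a root of unity for distinct $j,l\in I$, and so $h_3(P)\ll_s1$. Taking $h_0$ large, we may assume that $\Theta_P\ne0$ and $P\notin\Sigma$.

The Wronskian $W$, with respect to $t$, of any $\rho$ of the $\rho+1$ functions $\psi_ju^j$ is nonzero. Up to a constant factor, it does not depend on which function is omitted. At $x\in\Sigma$, omit an index $j$ for which $\ord_xf^j$ is least. This gives
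$$\ord_xW\ge N\Bigl(\sum_{j\in J'}\ord_xf^j-\min_{j\in J'}\ord_xf^j\Bigr)-\rho\ord_xE_0-O_s(1).$$
The sum of the right side over $x\in\Sigma$ is $N\Delta_{J'}-\rho\tau D-O_s(1)$. Now $W$ is regular outside $\Sigma$, and $\Delta_{J'}\ge\rho\mu$ by the choice of $\mu$. Hence
$$\ord_PW\le\rho\tau D-N\Delta_{J'}+O_s(1)\le\rho\eta N+O_s(1)\le N/s+O_s(1).$$
As $\Theta_P$ is a nonzero member of the span, $\ord_P\Theta_P\le\ord_PW+\rho-1$. We may therefore take $M=N/s+O_s(1)$ in Proposition~\ref{key}, and we obtain
$$G_2(P)\le\bigl(O(N/s)+O_s(1)\bigr)(1+h_3(P))+O_s(N).$$
The first implied constant does not depend on $s$. It remains to choose $s$ large in terms of $\epsilon$, and then $h_0$ and $N_1$ large in terms of $s$.
\end{proof}

\subsection{The proofs of Theorem~\ref{main} and the corollaries}\label{secmain}

\begin{proof}[Proof of Theorem~\ref{main}]
By \cite{Zhang}, there is a constant $c_2>0$ such that only finitely many points of $X(\Qb)$ have $h(P)<c_2$. Fix $\delta\le\delta_0$ with $c\delta(1+1/c_2)\le\epsilon$, where $c$ and $\delta_0$ are as in Theorem~\ref{count3}. Let $N\ge\max(\delta^{-8},N_1)$, and consider the points with
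$$h(P)\ge c_2\qquad\text{and}\qquad G(P,N)>\epsilon Nh(P).$$
By Theorem~\ref{count3}, their number is bounded independently of $N$. They form a set stable under $\operatorname{Gal}(\Qb/k)$, so their degrees are bounded independently of $N$. Their heights are bounded too, by Proposition~\ref{large}.

By Northcott's theorem, every point at which the desired inequality fails for some such $N$ lies in one finite set. At each point of this set having two multiplicatively independent coordinates, we have $h(P)>0$, and (\ref{eqCZ}) gives the inequality for all large $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{degree}]
The trivial bound suffices when $\min(d,N)$ is bounded, so assume that it is large. For (a), take $\delta=\min(d,N)^{-1/10}$ in Theorem~\ref{count3}. For (b), take $\delta=\min(d,N)^{-1/5}$ in Theorem~\ref{count2}. In either case, the exceptional set is stable under $\operatorname{Gal}(\Qb/k)$ and has fewer than $d/[k:\Q]$ elements. It therefore cannot contain $P$.
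\end{proof}

\begin{proof}[Proof of Corollary~\ref{ring}]
Let $\mathcal O=\Z[T]/(T^N-1)$, and let $\widetilde{\mathcal O}=\prod_{d\mid N}\Z[\zeta_d]$ be its normalization. The discriminant of $T^N-1$ is $\pm N^N$, so $[\widetilde{\mathcal O}:\mathcal O]\le N^{N/2}$. Let $\mathfrak a=(f^N-1,g^N-1)\subset\mathcal O$. The group $\mathfrak a\widetilde{\mathcal O}/\mathfrak a$ is a quotient of $(\widetilde{\mathcal O}/\mathcal O)^2$, and hence
$$\#A_N\le[\widetilde{\mathcal O}:\mathcal O]\cdot\#(\widetilde{\mathcal O}/\mathfrak a\widetilde{\mathcal O}).$$
The logarithm of the last factor is the contribution of the finite places to $\sum_{\zeta^N=1}G_\zeta$, where $G_\zeta=\hg(f(\zeta)^N-1,g(\zeta)^N-1)$. Thus
$$\log\#A_N\le\tfrac12N\log N+\sum_{\zeta^N=1}G_\zeta.$$

Since $A_N$ is finite, each $G_\zeta$ is finite, and so is $O(N)$. We may assume that $N$ is large. Put $\delta_1=(\log N/N)^{1/4}$, and apply Theorem~\ref{count2} to the curve parametrized by $(f,g,T)$. For $\delta_1\le\delta\le\delta_0$, it shows that $O(\delta^{-4}\log N)$ of the $G_\zeta$ exceed $c\delta N$; this count absorbs the finitely many zeros of $fg$. Summing over dyadic values of $\delta$ gives
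$$\sum_{\zeta^N=1}G_\zeta\ll\delta_1N^2+\delta_1^{-3}N\log N\ll N^{7/4}(\log N)^{1/4},$$
as required.
\end{proof}

\end{document}
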